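\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\m}{\mathfrak m}
\newcommand{\kb}{{\overline k}}
\newcommand{\rup}[1]{\lceil #1\rceil}
\newcommand{\rdown}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\divi}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremIntro}{Theorem}
\renewcommand{\thetheoremIntro}{\Alph{theoremIntro}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
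\newtheorem{setting}[theorem]{Setting}
\numberwithin{equation}{theorem}

\title[Quasi-$F$-regularity of klt threefolds]{Quasi-$F$-regularity of klt threefolds:\\ the exact set of characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the primes $p$ for which every three-dimensional klt singularity of characteristic $p$ is quasi-$F$-split: they are $31$, $37$, and the primes $p\geq 43$. For these primes, we prove that every $F$-finite three-dimensional local pair of klt type with standard coefficients is quasi-$F$-regular. The ring need not be $\Q$-factorial or $\Q$-Gorenstein, and its residue field need not be perfect.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In dimension two, Frobenius splittings describe klt singularities well: these singularities are strongly $F$-regular as soon as $p>5$ \cite{Har98}. In dimension three the description breaks down, as there are canonical singularities which are not $F$-pure in every characteristic \cite{CTW18}. Yobuko's \emph{quasi-$F$-splitting} \cite{Yob19}, in which the structure sheaf is replaced by truncated Witt vectors, is flexible enough to recover it.

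Kawakami, Takamatsu, Tanaka, Witaszek, Yobuko and Yoshikawa proved that $\Q$-factorial affine klt threefolds over a perfect field of large characteristic are quasi-$F$-split \cite[Theorem A]{KTT1}. They then obtained the bound $p>41$ and a counterexample for $p=41$ \cite{KTT2}, and strengthened the conclusion to quasi-$F$-regularity \cite{KTT3}. As recorded in the survey \cite{KTY26}, the best result so far is that a three-dimensional $\Q$-factorial klt local ring, essentially of finite type over a perfect field of characteristic $p>41$, is quasi-$F$-regular. In dimension four there are counterexamples for every $p$ \cite{TY26}.

This article settles all the primes below $41$ and removes the hypotheses on the class group and on the base field. The set of primes for which the theorem holds turns out not to be an interval. Put
\[
\cP:=\{31,37\}\cup\{p \text{ prime}\mid p\geq 43\}.
\]

\begin{theoremIntro}[Subsection \ref{ss:proofA}]\label{A}
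For a prime $p$, the following are equivalent.
\begin{enumerate}
\item $p\in\cP$.
\item Let $R$ be any three-dimensional $F$-finite normal local domain of characteristic $p$, and let $\Delta$ be a $\Q$-divisor with standard coefficients such that $(\Spec R,\Delta)$ is of klt type. Then $(\Spec R,\Delta)$ is quasi-$F$-regular.
\item Every three-dimensional $\Q$-factorial canonical isolated hypersurface singularity over $\overline\F_p$ is quasi-$F$-split.
\end{enumerate}
\end{theoremIntro}

\noindent Here $(X,\Delta)$ is \emph{of klt type} if $(X,\Gamma)$ is klt for some $\Gamma\geq\Delta$; the divisor $K_X+\Delta$ need not be $\Q$-Cartier. It follows that for $p\in\cP$ every affine klt threefold over an $F$-finite field is quasi-$F$-split, and that klt varieties of any dimension are quasi-$F$-split in codimension three (Corollary \ref{c:codim3}).

The global input is the following. Over algebraically closed fields of characteristic $p>41$, log del Pezzo pairs with standard coefficients were shown to be quasi-$F$-split in \cite[Theorem 5.9]{KTT2}.

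\begin{theoremIntro}[Theorem \ref{t:surface}]\label{B}
A surface pair of Fano type with standard coefficients over an $F$-finite field of characteristic $p\in\cP$ is uniformly quasi-$F^\infty$-split.
\end{theoremIntro}

The overall plan is that of \cite{KTT1}: extract a plt divisor, treat it with the higher Cartier operator, and apply inversion of adjunction. We now describe what has to be added.

\subsection{Inversion of adjunction across walls}
The known forms of inversion of adjunction for quasi-$F$-splittings (\cite[Corollary 4.12]{KTT1}, \cite{TWY24}) need one model on which $-(K+S+\Delta)$ and $-S$ are both semiample, where $S$ is the plt divisor. A plt blow-up need not have this property if $K_X+\Delta$ is not $\Q$-Cartier. We use the ample models of $-(K+\Delta+tS)$ for all $t\geq1$ instead. Top local cohomology does not see small modifications, so each pole order along $S$ can be treated on its own model (Theorem \ref{t:IOA}).

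\subsection{A gap for thresholds}
The Cartier operator meets an obstruction only when a certain numerical threshold lies in $(1-\frac1p,1-\frac1{p+1}]$. Koll\'ar proved in characteristic zero that such thresholds are at most $\frac{41}{42}$ \cite{Kol94}, which explains the bound $p>41$. The primes $31$ and $37$ come from the following refinement.

\begin{theoremIntro}[Theorem \ref{t:gap}]\label{C}
Let $(S,tC+B)$ be a projective klt surface pair of Picard rank one over an algebraically closed field of characteristic $p\geq31$, where $B$ has standard coefficients and $C$ is a prime divisor not contained in $B$. If $K_S+tC+B\equiv0$ and $t>\frac{30}{31}$, then $t\in\{\frac{35}{36},\frac{41}{42}\}$.
\end{theoremIntro}

\noindent Over $\mathbb C$, pairs of this kind fall within the classification of exceptional log del Pezzo surfaces \cite{Sho00,Kud03}. Our proof uses neither that classification nor Koll\'ar's bound.

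\subsection{Imperfect fields}
A klt surface over an imperfect field need not be geometrically normal. The vanishing that we need can be checked on a Mori fibre space, and so the next result is sufficient.

\begin{theoremIntro}[Theorem \ref{t:geom}]\label{D}
A log del Pezzo pair of Picard rank one with standard coefficients, whose field of constants is separably closed of characteristic $p\geq31$, is geometrically normal and geometrically klt.
\end{theoremIntro}

\medskip\noindent\textbf{Overview.}
Section \ref{s:prelim} lists the results that we quote. Section \ref{s:IOA} reduces the positive part of Theorem \ref{A} to Theorem \ref{B}. Section \ref{s:rankone}, which does not involve Witt vectors, contains Theorems \ref{C} and \ref{D}. The proofs are completed in Section \ref{s:cartier}, and the counterexamples are in the appendix.

\section{Preliminaries}\label{s:prelim}

\subsection{Notation}
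Schemes are Noetherian and of characteristic $p>0$. We follow \cite{Kol13} for singularities of pairs, and use the minimal model program for excellent surfaces \cite{Tan18} freely.
\begin{enumerate}
\item For a $\Q$-divisor $D$ we write $\cO(D)=\cO(\rdown D)$.
\item A $\Q$-divisor $B=\sum(1-\frac1{m_i})B_i$ with $m_i\in\Z_{\geq2}$ has \emph{standard coefficients}, and $m_i$ is the \emph{order} of $B_i$. Other prime divisors have order $1$. We let $\Div(S,B)$ be the group generated by the divisors $\frac1\nu\Gamma$, where $\Gamma$ is a prime divisor on $S$ of order $\nu$. Every $G\in\Div(S,B)$ satisfies $\{G\}\leq B$.
\item A projective surface pair $(S,B)$ is \emph{log del Pezzo} if it is klt and $-(K_S+B)$ is ample. It is \emph{of Fano type} if $(S,B')$ is log del Pezzo for some $B'\geq B$.
\item Differentials are taken over $\F_p$ unless a base is indicated.
\item If $Z$ is projective over a local ring $(R,\m)$, then $H^i_\m(Z,-)=H^iR\Gamma_\m R\Gamma(Z,-)$. In our situations its Matlis dual is the completion of $\mathrm{Ext}^{\dim Z-i}(-,\omega_Z)$, provided that $i=\dim Z$ or $Z$ is Cohen--Macaulay (see \cite[Section 2]{TWY24}).
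\end{enumerate}

\subsection{Quasi-$F$-splittings}
Let $Z$ be a normal integral scheme of dimension $d$, projective over an $F$-finite local domain $(R,\m)$, which may be a field. For a $\Q$-divisor $D$, the sheaf $W_n\cO_Z(D)$ consists of the Witt vectors $(\varphi_0,\dots,\varphi_{n-1})$ with $\varphi_i\in\cO_Z(p^iD)$; see \cite[Section 2]{KTT1}. Put
\[
M_n(D):=H^d_\m(Z,W_n\cO_Z(D)),\qquad
N_n(D):=\bigcup_{e>0}\ker\big(F^e\colon M_n(D)\to M_n(p^eD)\big).
\]
Both are inverse systems in $n$. Frobenius commutes with the maps in the exact sequence
\[
H^{d-1}_\m(Z,\cO_Z(D))\to M_{n-1}(pD)\xrightarrow{V}M_n(D)\xrightarrow{\rho}M_1(D)\to0.\tag{$*$}
\]

\begin{definition}
Let $\Delta$ be a $\Q$-divisor with $\rdown\Delta=0$.
\begin{enumerate}
\item $(Z,\Delta)$ is \emph{quasi-$F$-split} if, for some $n$, the map $\rho$ vanishes on the kernel of $F$ in $M_n(K_Z+\Delta)$.
\item $(Z,\Delta)$ is \emph{uniformly quasi-$F^\infty$-split} if $\rho(N_n(K_Z+\Delta))=0$ for some $n$.
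\item $(\Spec R,\Delta)$ is \emph{quasi-$F$-regular} if there is an $n$ with the following property: for every effective divisor $G$, we have $\rho(N_n(K+\Delta+\epsilon G))=0$ for some small rational $\epsilon>0$.
\end{enumerate}
\end{definition}

\noindent These are the local cohomology forms of the definitions in \cite[Lemma 3.13]{KTT1} and \cite{TWY24}; to compare them, note that the right exact functor $H^d_\m$ preserves the pushouts used there. Clearly (3) implies (2), and (2) implies (1).

\begin{lemma}\label{l:twist}
Let $(S,B)$ be projective over a field and uniformly quasi-$F^\infty$-split. If $\{D\}\leq B$, then $\rho(N_n(D))=0$ for $n\gg0$.
\end{lemma}

\begin{proof}
Let $x\in N_n(D)$ with $\rho(x)\neq0$. Serre duality gives $\sigma\in H^0(S,\cO_S(K_S-\rdown D))$ with $\sigma\rho(x)\neq0$. The Teichm\"uller lift $[\sigma]$ maps $W_n\cO_S(D)$ to $W_n\cO_S(K_S+B)$, and $F^e([\sigma]x)=[\sigma^{p^e}]F^ex$. Hence $\rho(N_n(K_S+B))\neq0$, which is false for large $n$.
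\end{proof}

\subsection{Results on surfaces}
\begin{enumerate}
\item[(S1)] Let $(S,C+B)$ be a two-dimensional plt pair, where $C$ is prime and $B$ has standard coefficients, and let $P\in C$ be a closed point. At most one component of $B$ passes through $P$; let $\nu$ be its order, with $\nu=1$ if there is none. Then $(S,C+\rup B)$ is lc at $P$. The singularity at $P$ is cyclic, its determinant $n$ kills the local class group, and $P$ has order $n\nu$ in $B_C:=\Diff_C(B)$. If $G\in\Div(S,B)$ does not contain $C$, then $G|_C\in\Div(C,B_C)$, and $\cO_S(G)\to\cO_C(G|_C)$ is surjective with kernel $\cO_S(G-C)$ \cite[Lemma 2.30 and Proposition 2.29]{KTT1}. If the pair is lc but not plt at $P$, the different has coefficient $1$ there.
\item[(S2)] Suppose that every coefficient of a two-dimensional lc pair is standard or greater than $\frac56$. Then the pair stays lc when the coefficients greater than $\frac56$ are raised to $1$ \cite[Lemma 2.33]{KTT1}.
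\item[(S3)] Let $(S,T)$ be an lc surface pair over an algebraically closed field with $p>5$, where $T$ is reduced, and let $L$ be a Weil divisor. Kawakami \cite[Section 4, Theorems 1.2 and 1.4]{Kaw22} proved the following.
\begin{enumerate}
\item On a log resolution $f$, with $E=f^{-1}_*T+\Exc(f)$, sections of the reflexive hull of $\Omega^1_S(\log T)(-L)$ extend to sections of $\Omega^1(\log E)(-\rup{f^*L})$.
\item If $S$ is projective, $\kappa(K_S+T)=-\infty$ and $L$ is big, then this reflexive hull has no nonzero global sections.
\item If $S$ is projective, $\kappa(K_S)=-\infty$ and $L$ is nef and big, then $H^1(S,\cO_S(K_S+L))=0$.
\end{enumerate}
\item[(S4)] Over any field with $p\geq11$, a surface of Fano type has $H^1(\cO)=0$, and a regular del Pezzo surface is smooth over its field of constants \cite[Theorem 1.7 and Section 5]{BT22}.
\end{enumerate}

\subsection{Results on threefolds}
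Let $R$ be an $F$-finite normal local domain of dimension three with $p>5$. Recall that $(Z,\Delta)$ is \emph{globally $+$-regular} if $\cO_Z\to\pi_*\cO_{Z'}(\pi^*\Delta)$ splits for every finite surjection $\pi\colon Z'\to Z$ from a normal integral scheme. It is \emph{$+$-regular at $z$} if this holds for $\Spec\cO_{Z,z}$.
\begin{enumerate}
\item[(T1)] Projective log resolutions over $R$ exist, and may be chosen to carry an effective anti-ample exceptional divisor \cite{KW21}. Bertini's theorem holds on them. For $\Q$-factorial dlt pairs which are projective and birational over $R$, the MMP (with scaling, if desired) exists and terminates, and the base point free theorem holds in the klt case \cite[Sections 2 and 9]{BMP23}.
\item[(T2)] Let $h\colon Z'\to Z$ be a small projective birational morphism of normal threefolds over $R$. Let $(Z',S+\Delta)$ be plt, where $S$ is prime, $\Delta$ has standard coefficients, and $-(K_{Z'}+S+\Delta)$ is $h$-semiample. Then $(Z',\Delta)$ is globally $+$-regular over $\cO_{Z,z}$ for every closed point $z\in h(S)$. Indeed, the normalisation of $S$ with its different is globally $+$-regular over $z$ by \cite[Theorem 7.14]{BMP23}, and inversion of adjunction \cite[Corollary 7.5]{BMP23} applies.
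\item[(T3)] If $K_Z+\Delta$ is $\Q$-Cartier and $(Z,\Delta)$ is $+$-regular at $z$, then it is strongly $F$-regular at $z$ \cite{BST15}.
\end{enumerate}

\section{Inversion of adjunction}\label{s:IOA}

\begin{setting}\label{set}
Let $(R,\m)$ be an $F$-finite normal local domain of dimension three with $p>5$, and let $X=\Spec R$. Let $\Delta$ have standard coefficients, and let $(X,\Gamma)$ be klt with $\Gamma\geq\Delta$. Strict transforms of divisors keep their names.
\end{setting}

\begin{theorem}\label{t:IOA}
In Setting \ref{set}, suppose that all surface pairs of Fano type with standard coefficients over $R/\m$ are uniformly quasi-$F^\infty$-split. Then $(X,\Delta)$ is quasi-$F$-regular.
\end{theorem}

\subsection{A chain of small modifications}
We start with the usual construction of a Koll\'ar component (cf.\ \cite{Xu14}).

\begin{lemma}
There is a projective birational morphism $Y\to X$, with $Y$ $\Q$-factorial, which has exactly one exceptional prime divisor $S$, and $S$ lies over $\m$. Moreover, there is an effective $\Q$-divisor $H$ such that $(Y,S+\Gamma+H)$ is plt and
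\[
K_Y+S+\Gamma+H\sim_\Q0,\qquad H\sim_\Q-\alpha S,
\]
where $\alpha>0$ is the log discrepancy of $S$ for $(X,\Gamma)$.
\end{lemma}

\begin{proof}
Take a log resolution of $(X,\Gamma)$ and $\m$ with an effective anti-ample exceptional divisor $P_1$. Write $\m\cO=\cO(-P_0)$, and let $\alpha_j$ be the log discrepancies of the exceptional divisors $E_j$. For small $\epsilon>0$, a general small perturbation $P=\sum c_jE_j$ of $P_0+\epsilon P_1$ is anti-ample, and $c=\min\alpha_j/c_j$ is attained at a single divisor $S$, which is a component of $P_0$. Choose a general $H\sim_\Q-cP$ with small coefficients. The boundary $\sum E_j+\Gamma+H$ is dlt, and
\[
K+\textstyle\sum E_j+\Gamma+H\sim_\Q\sum(\alpha_j-cc_j)E_j .
\]
By the negativity lemma, its MMP over $X$ contracts precisely the divisors $E_j\neq S$. Let $Y$ be the result.
\end{proof}

Put $D_t:=K_Y+\Delta+tS$ and $D_\infty:=S$. Then
\begin{equation}\label{e:Dt}
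-D_t\sim_\Q(\Gamma-\Delta)+\Big(1+\frac{t-1}\alpha\Big)H .
\end{equation}

\begin{lemma}\label{l:models}
For rational $t>1-\alpha$ and for $t=\infty$, the divisor $-D_t$ has an ample model $Z_t$ over $X$, and the following hold.
\begin{enumerate}
\item $Z_t$ is isomorphic to $Y$ in codimension one.
\item There are numbers $\max\{0,1-\alpha\}<t_0<t_1=1<\dots<t_l=\infty$, rational except for the last, such that $Z_t$ is independent of $t\in(t_{i-1},t_i)$ and maps to both $Z_{t_{i-1}}$ and $Z_{t_i}$.
\item Let $S_t$ be the normalisation of $S\subseteq Z_t$. Then $(S_t,\Diff_{S_t}(\Delta))$ is of Fano type and has standard coefficients.
\end{enumerate}
\end{lemma}

\begin{proof}
The pair $(Y,(1-\epsilon\alpha)S+\Gamma+(1-\epsilon)H)$ is klt with $\Q$-trivial log canonical divisor, and every divisor is big over $X$. By (T1), every divisor therefore has an MMP ending with a semiample divisor. By \eqref{e:Dt}, an MMP for $-D_t$ cannot contract $S$, and so it consists of flips.

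The model $Z_\infty$ does not contract $S$, because $S$ is the pullback of its image there. Thus $H$ is ample on $Z_\infty$, and the sections of a multiple of $H$ restrict to generators of the function field of $S$. By \eqref{e:Dt}, the map defined by a multiple of $-D_t$ is also birational on $S$. This proves (1).

For (2), make $-S$ nef, fix $t_0$ slightly less than $1$, and run a $(-D_{t_0})$-MMP over $Z_\infty$. Now $-D_t$ is nef for $t\gg0$. A $(-D_{t_0})$-MMP with scaling of $H$ then divides $[t_0,\infty]$ into finitely many intervals, on each of which all the $-D_t$ are semiample on one model. Insert $1$ as an endpoint and increase $t_0$ if necessary.

For (3), note that $(Z_t,S+\Gamma+H)$ is crepant to $(Y,S+\Gamma+H)$, hence plt. Differents and restrictions to $S_t$ are computed at points of codimension two, where $Z_t$ is $\Q$-factorial, so the coefficients are standard by (S1). The boundary $\Diff(\Delta)+(\Gamma-\Delta+H)|_{S_t}$ is klt with $\Q$-trivial log canonical divisor, and $H|_{S_t}$ is big by the second paragraph. Writing a small multiple of $H|_{S_t}$ as the sum of an ample and an effective divisor gives (3).
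\end{proof}

Fix $s=1-p^{-r}\in(t_0,1)$. If $h\colon Z'\to Z$ is one of the morphisms in (2), then $h_*W_n\cO_{Z'}(D)=W_n\cO_Z(D)$, the sheaf $R^1h_*W_n\cO_{Z'}(D)$ is supported at closed points, and the higher direct images vanish. By the Leray spectral sequence, \emph{the modules $M_n(D)$ and $N_n(D)$, and the maps between them, are the same on all the models $Z_t$ with $t\geq s$}.

\begin{lemma}\label{l:plus}
For $t\geq s$, the pair $(Z_t,\Delta)$ is $+$-regular at every closed point.
\end{lemma}

\begin{proof}
For $i\geq1$, let $h\colon Z^-\to Z_{t_i}$ be the morphism from the model of $(t_{i-1},t_i)$. Both $K+\Delta$ and $S$ are $\Q$-Cartier on $Z^-$. If $t_i<\infty$, then $S$ is $h$-ample and $-D_1\sim_{\Q,h}(t_i-1)S$. If $t_i=\infty$, then $-D_1$ is $h$-ample. In both cases (T2) applies. It proves the assertion at the points of $S\subseteq Z_{t_i}$ and at the points of $Z^-$ above them.

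As $-S$ is ample on $Z_\infty$, every closed point of $Z_\infty$ lies on $S$. For $t_i<\infty$, the two neighbouring models are isomorphic to $Z_{t_i}$ over $Z_{t_i}\setminus S$, because $S$ or $-S$ is relatively ample on them. The lemma follows by descending induction on $i$.
\end{proof}

\subsection{Asymptotic statements}
Let $\Lambda:=\Z(K_Y+\Delta)+\Z S$. Every $D\in\Lambda$ satisfies $\{D\}\leq\Delta$. For $a>0$, the \emph{slope} of $a(K_Y+\Delta)+bS$ is $b/a$. Let $\Lambda^+$ be the subset where $b\geq a\geq1$.

\begin{lemma}\label{l:asymp}
\begin{enumerate}
\item If $D\in\Lambda$ has slope $t\geq s$, then $H^2_\m(Z_t,W_n\cO(p^eD))=0$ for $e\gg0$ and all $n$.
\item $F\colon M_1(D)\to M_1(pD)$ is injective for all but finitely many $D\in\Lambda^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $D'\in\Lambda$ be $\Q$-Cartier on $Z_t$, and work at a closed point. For each finite cover $\pi$ on which $\pi^*D'$ is principal, Lemma \ref{l:plus} shows that $\cO(D')\to\pi_*\cO(\pi^*D')$ splits. So the local cohomology of $\cO(D')$ injects into that of the absolute integral closure, which is Cohen--Macaulay \cite{HH92}. Hence $\cO(D')$ is Cohen--Macaulay (cf.\ \cite{PS14}). This applies to $0$ and to all $p^eD$. The latter fall into finitely many classes modulo an anti-ample Cartier multiple of $D$, so duality and Serre vanishing give (1) for $n=1$. The general case follows by filtering with $V$.

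(2) Suppose that injectivity fails for infinitely many $D$. We may assume that their slopes lie in one interval $[t_{i-1},t_i]$. Choose positive multiples $A_1,A_2\in\Lambda$ of $-D_{t_{i-1}},-D_{t_i}$ which are Cartier on the respective ample models. After passing to a subsequence, $D=D'-a_1A_1-a_2A_2$, where $D'\in\Lambda$ is fixed and each integer $a_j$ is either always zero or tends to infinity. Let $Z$ be the ample model of the sum of those $A_j$ with $a_j\to\infty$.

By Lemma \ref{l:plus}, the map $\cO_Z(D')\to F_*\cO_Z(pD')$ splits locally, so its $\omega_Z$-dual is surjective. By Fujita vanishing \cite{Kee03} for the kernel, this dual is eventually surjective on global sections after twisting by $a_1A_1+a_2A_2$. By duality, $F$ is then injective on $M_1(D)$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{t:IOA}}
Call $D\in\Lambda^+$ \emph{good} if the system $N_\bullet(D)$ is pro-zero, that is, for each $m$ the map $N_n(D)\to N_m(D)$ is zero for $n\gg0$.

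\medskip\noindent\textbf{Step 1.} \emph{If $D\in\Lambda^+$ is good and $0<\epsilon\leq1$, then $\rho(N_n(D-\epsilon S))=0$ for $n\gg0$.}

Work on $Z_t$, where $t$ is the slope of $D$. After a linear equivalence, $S$ does not appear in $D$. Let $W_n\mathcal I_S(D)$ be the kernel of the restriction $W_n\cO(D)\to W_n\cO_{S_t}(D|_{S_t})$. By (S1), the cokernel is supported at closed points. Hence we have an exact sequence
\[
H^2_\m(W_n\cO(D))\to H^2(S_t,W_n\cO_{S_t}(D|_{S_t}))\xrightarrow{\partial}H^3_\m(W_n\mathcal I_S(D))\to M_n(D),
\]
compatible with Frobenius and with the transition maps. We also have $W_n\cO(D-\epsilon S)\subseteq W_n\mathcal I_S(D)$, with equality for $n=1$.

By Lemma \ref{l:models}(3), (S1) and Lemma \ref{l:twist}, there is an $m$ with $\rho(N_m(D|_{S_t}))=0$. Take $x\in N_n(D-\epsilon S)$ with $n\gg m$, and let $x'$ be its image in $H^3_\m(W_m\mathcal I_S(D))$. As $D$ is good, $x'=\partial y$ for some $y$. For $e\gg0$ we have $\partial F^ey=F^ex'=0$, and so $F^ey=0$ by Lemma \ref{l:asymp}(1). Therefore $\rho(y)=0$, and $\rho(x)=\partial\rho(y)=0$.

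\medskip\noindent\textbf{Step 2.} \emph{Every $D\in\Lambda^+$ is good.}

Suppose that $x\in N_n(D)$ and $\rho(x)=0$. Then $x=Vy$ by $(*)$, and $VF^ey=0$ for $e\gg0$. By Lemma \ref{l:asymp}(1), we get $F^ey=0$. Thus
\[
N_n(D)\cap\ker\rho\subseteq V(N_{n-1}(pD)).\tag{$**$}
\]
If $F$ is injective on $M_1(p^iD)$ for all $i\geq0$, induction on $n$ now gives $N_n(D)=0$. By Lemma \ref{l:asymp}(2), only finitely many elements of $\Lambda^+$ are not good. If there are any, choose one, $D=a(K_Y+\Delta)+bS$, with $a+b$ maximal. Then $D+S$ is good, so $\rho(N_n(D))=0$ for $n\gg0$ by Step 1. As $pD$ is good too, $(**)$ shows that $D$ is good, a contradiction.

\medskip
From now on, let $D:=D_s$ and $Z:=Z_s$. Applying Steps 1 and 2 to $D_1$, we fix $n$ with $\rho(N_n(D))=0$. The next step adapts the test element argument of \cite{SS10}.

\medskip\noindent\textbf{Step 3.} \emph{There is an $i_0\geq r$ such that, for $i\geq i_0$ and $0\neq c\in R$, the map $[c]F^e\colon M_n(p^iD)\to M_n(p^{i+e}D)$ is injective for all $e\gg0$.}

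Choose $0\neq c_0\in\m$ such that $\Spec R[1/c_0]$ is regular, misses $\Delta$, and is isomorphic to its preimage in $Z$. By Lemma \ref{l:plus} and (T3), the pair $(Z,\Delta)$ is strongly $F$-regular. So there is an $e_0>0$ such that $c_0F^{e_0}\colon\cO_Z(D')\to F^{e_0}_*\cO_Z(p^{e_0}D')$ splits locally for all $D'\in\Lambda$. By duality and Serre vanishing, $c_0F^{e_0}$ is injective on $M_1(p^iD)$ for all $i$ beyond some $i_0$. It follows that $F$, and $c_0^jF^{je_0}$ for every $j$, are injective on these modules.

Given $c$, the regularity of $R[1/c_0]$ provides $e_1$ and a linear map $\psi\colon F^{e_1}_*R[1/c_0]\to R[1/c_0]$ with $\psi(c)=1$. After multiplying by a power of $c_0$, we may assume that $\psi$ maps $F^{e_1}_*\cO_Z(p^{e_1}\Delta)$ to $\cO_Z$ and that $\psi(c)=c_0^j$. Then $\psi$ maps $F^{e_1}_*\cO_Z(p^{e_1}D')$ to $\cO_Z(D')$ for all $D'\in\Lambda$, and
\[
\psi\circ cF^{e_1+je_0}=c_0^jF^{je_0}.
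\]
Hence $cF^e$ is injective on $M_1(p^iD)$ for $i\geq i_0$ and $e\geq e_1+je_0$.

Enlarge $i_0$ so that $H^2_\m(Z,\cO(p^iD))=0$ for $i\geq i_0$. By $(*)$, the module $M_n(p^iD)$ is filtered with quotients $M_1(p^{i+u}D)$ for $0\leq u<n$, on which $[c]F^e$ acts as $c^{p^u}F^e$. This proves Step 3.

\medskip\noindent\textbf{Step 4.} \emph{Conclusion.}

It is enough to consider $G=\divi(c)$ with $0\neq c\in R$. Let $\pi\colon Z\to X$ be the projection, take $e\gg0$, and put $\epsilon=p^{-e-i_0}$. Then $W_n\cO_Z(D+\epsilon\pi^*G)=W_n\cO_Z(D)$. Since $\Delta\leq\Gamma$ and $s>1-\alpha$, pullback gives a map
\[
W_n\cO_X(K_X+\Delta+\epsilon G)\to\pi_*W_n\cO_Z(D+\epsilon\pi^*G),
\]
and likewise for the multiples of these divisors by powers of $p$. The induced map on $M_1$ is the isomorphism $H^3_\m(X,\omega_X)\cong H^3_\m(Z,\omega_Z)$.

Let $x\in M_n(D)$ be the image of an element of $N_n(K_X+\Delta+\epsilon G)$. For $u\gg0$, the class $F^{u+e+i_0}x$ vanishes in $M_n(p^{u+e+i_0}D+p^u\pi^*G)$. Multiplying by $[c^{p^u}]$, we obtain $F^u([c]F^eF^{i_0}x)=0$ in $M_n(p^{u+e+i_0}D)$. Step 3, applied to $1$ and to $c$, gives $F^{i_0}x=0$. Thus $x\in N_n(D)$ and $\rho(x)=0$. As $n$ does not depend on $G$, the theorem follows. \qed

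\section{Log del Pezzo surfaces of Picard rank one}\label{s:rankone}

Throughout this section, $p\geq31$. On a Hirzebruch surface $\F_e$, we denote a fibre by $\ell$ and a minimal section by $\sigma$. We also write $\ell$ for a fibre of other rulings.

\subsection{One-forms}

\begin{proposition}\label{p:BS}
Let $(S,B)$ be a log del Pezzo pair of Picard rank one with standard coefficients over an algebraically closed field, and let $U$ be its log smooth locus. Let $G\in\Div(S,B)$ be ample, and suppose that $G$ is non-integral along every component of $B$ whose order is prime to $p$. Then
\[
H^0(U,\Omega^1_U(\log\rup B)(-\rup G))=0.
\]
\end{proposition}

\begin{proof}
Let $\omega$ be a section. For a prime divisor $v$ over $S$, let $\ord_v\omega$ be the order of $\omega$ as a rational section of $\Omega^1(\log v)$, and let $v(G)$ be the coefficient of $v$ in the pullback of $G$.

\medskip\noindent\textbf{Step 1.} \emph{We have $\ord_v\omega\geq v(G)$ for all $v$.}

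This is local on $S$. Write $B=B'+B''$, where $B''$ consists of the components of order divisible by $p$. By (S2), the pair $(S,B'+\rup{B''})$ is lc. For $a\gg0$, the Cartier index of $p^aB'$ is prime to $p$. The associated cyclic cover $\pi\colon S^\sharp\to S$ is tame. In codimension one it is ramified only along the components of $B'$, with indices equal to their orders. Hence $(S^\sharp,T)$ is lc for the reduced divisor $T=\pi^*\rup{B''}$.

Along the preimage of $B'$, the divisor $\pi^*G$ is integral and strictly smaller than $\pi^*\rup G$. So $\pi^*\omega$ is a reflexive section of $\Omega^1(\log T)(-\rup{\pi^*G})$. Now (S3)(a) gives the inequality on $S^\sharp$. It descends to $S$, because a tame extension of divisorial valuations is log \'etale.

\medskip\noindent\textbf{Step 2.} \emph{The points at which $(S,\rup B)$ is not lc.}

Let $V$ be the exceptional curve of a plt blow-up of $(S,B)$ at such a point. By (S1), the boundary $V+\rup B$ is lc along $V$. The different of $B$ on $V$ has three points. Indeed, with fewer points we would have $(K+V+\rup B)\cdot V\leq0$, and $(S,\rup B)$ would be lc. Their orders $(m_1,m_2,m_3)$ are $(2,2,m)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$.

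The log discrepancy of $V$ is $(\sum\frac1{m_i}-1)/|V^2|$. Moreover, $V^2\equiv\sum q_i/n_i$ modulo $\Z$, where $n_i\mid m_i$ are the determinants of the singularities on $V$ and $\gcd(q_i,n_i)=1$. So the log discrepancy is at most $1$, unless the orders are $(2,2,m)$ with $m$ odd and $|V^2|=\frac1{2m}$.

In that case $\{n_1,n_2\}=\{1,2\}$ and $n_3=m$, so the resolution graph is a chain of determinant $2m|V^2|=1$. Hence the point is smooth, $V$ is a blow-up with weights $(2,m)$, and $B=\frac12B_1$ with $B_1=\{y^2=x^m\}$ in formal coordinates. We call such a point a \emph{cusp of type $m$} (compare the special points of \cite{KTT2}).

\medskip\noindent\textbf{Step 3.} \emph{The case where there is a cusp of type $m$ with $p\mid m$.}

Let $f\colon Y\to S$ be the minimal resolution, write $K_Y+\Delta=f^*(K_S+B)$, and put $E=\Exc(f)+f_*^{-1}\rup B$. On $Y$, the curve $B_1$ has $p_a\geq\frac{m-1}2\geq15$. This is impossible on $\bP^2$, where its degree would be at most $5$. So the rational surface $Y$ maps to some $\F_e$, and $\Delta\cdot\ell<2$ gives $B_1\cdot\ell\in\{2,3\}$.

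Suppose that the image of $B_1$ has class $3\sigma+b\ell$, where $b\geq3e$. Then $\sigma$ has coefficient less than $\frac12$. Intersecting the anti-nef pushforward of $K_Y+\Delta$ with $\sigma$ gives $b\leq2e+4$. Thus $e\leq4$ and $p_a\leq2b-3e-2\leq10$, a contradiction.

Hence $B_1\cdot\ell=2$. The system $|K_Y+B_1|$ is vertical of dimension at least $14$, so $(K_Y+B_1)\cdot V\geq14$ for every horizontal curve $V$. If $V$ is exceptional with $V^2=-b$, its coefficient in $\Delta$ is at least $(b-2+\frac12B_1\cdot V)/b\geq\frac12$. So all horizontal components of $E$ have coefficient at least $\frac12$, and $E\cdot\ell\leq3$.

For general $\ell$, the bundle $\Omega^1_Y(\log E)|_\ell$ is therefore an extension of line bundles of degree at most $1$. On the other hand, $\rup{f^*G}\cdot\ell\geq f^*G\cdot\ell+\frac12B_1\cdot\ell>1$. By Step 1, we get $\omega=0$.

\medskip\noindent\textbf{Step 4.} \emph{The remaining case.}

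Construct $f\colon Y\to S$ as follows. At a cusp of type $m$, blow up $\frac{m-1}2$ times to make $B_1$ smooth. At the other points of Step 2, extract $V$. Then take the minimal resolution. We have $K_Y+\Delta=f^*(K_S+B)$ with $\Delta\geq0$. Let $E$ be the sum of $f_*^{-1}\rup B$ and the exceptional curves not lying over cusps. It has normal crossings by the classification of lc surface pairs.

At a cusp put $\phi=y^2-x^m$. As $p\nmid2m$, the forms $d\phi/\phi$ and $(my\,dx-2x\,dy)/\phi$ are a basis of the reflexive logarithmic forms: their product is $-2m\,dx\wedge dy/\phi$. The $i$-th exceptional curve $v$ has $v(x)=1$, $v(y)=i$ and $v(\phi)=2i$. So both basis elements have order at least $1-i$, whilst $v(\rup G)=v(G)+i$. Thus $v(G)\in\Z$ and $\ord_v\omega\geq v(G)+1$. Together with Step 1, this shows that $\omega$ is a section of $\Omega^1_Y(\log E)(-L)$ for the big divisor $L=\rup{f^*G}$.

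Let $T\leq E$ be the sum of the curves along which $\omega$ has nonzero residue. Then $\omega$ is a section of $\Omega^1_Y(\log T)(-L)$, and $L$ has non-positive degree on each component of $T$. So $T$ supports no nonzero effective nef divisor, and hence it is negative definite. Choose a nef and big divisor $A$ which is trivial on $T$. Then
\[
(K_Y+T)\cdot A=K_Y\cdot A\leq(K_Y+\Delta)\cdot A<0 .
\]
Therefore $\kappa(K_Y+T)=-\infty$, and $\omega=0$ by (S3)(b).
\end{proof}

\subsection{The gap theorem}

\begin{theorem}\label{t:gap}
Let $(S,tC+B)$ be as in Theorem \ref{C}, and write $t=1-\frac1\mu$, so that $\mu>31$. Then $(S,C+B)$ is plt, $C\cong\bP^1$, the different $\Diff_C(B)$ consists of three points of orders $2,3,7$, and $\mu\in\{36,42\}$.
\end{theorem}

\begin{proof}
By (S2), the pair $(S,C+B)$ is lc. Put
\[
\delta:=(K_S+C+B)\cdot C=C^2/\mu>0 .
\]

\noindent\textbf{Step 1.} \emph{The pair $(S,C+B)$ is plt, $C\cong\bP^1$, and the different has three points, whose orders are $(2,3,m)$ with $7\leq m\leq15$, or $(2,4,5)$, $(2,4,6)$, $(2,5,5)$ or $(3,3,4)$.}

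Let $f\colon Y\to S$ be the minimal resolution, with strict transforms $C_Y$ and $B_Y$. Write
\[
f^*(K_S+tC+B)=K_Y+tC_Y+\Xi,\qquad f^*(K_S+C+B)=K_Y+C_Y+\Xi_1 .
\]
Then $0\leq\Xi\leq\Xi_1$ and $\rdown\Xi=0$. A curve meeting $C_Y$ which is exceptional or lies in $B_Y$ has coefficient at least $\frac12$ in $\Xi_1$. We have $\delta=2p_a(C_Y)-2+\Xi_1\cdot C_Y$ and
\begin{equation}\label{e:30}
30\delta<(\mu-1)\delta=-(K_S+B)\cdot C\leq-(K_Y+B_Y)\cdot C_Y .
\end{equation}

Suppose that $p_a(C_Y)\geq1$, so that $\delta\geq\frac12$. Contract $Y$ to $Z=\bP^2$ or $\F_e$, and let $C_Z$ be the image of $C_Y$. On $\bP^2$ we have $\deg C_Z\leq3$. On $\F_e$ we have $C_Z\cdot\ell=2$, so $\sigma$ has coefficient at most $2/\mu$. Intersecting with $\sigma$ gives $e\leq2$. Then $-K_Z$ is nef and $-K_Z\cdot C_Z\leq8/t$. In both cases $-K_Y\cdot C_Y\leq-K_Z\cdot C_Z\leq9$, contradicting \eqref{e:30}.

So $C_Y\cong\bP^1$. Put $n=C_Y^2$ and $N=\rup\Xi\cdot C_Y$. Then
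\begin{equation}\label{e:n}
\tfrac N2-2\leq\delta,\qquad 30\delta<n+2-B_Y\cdot C_Y .
\end{equation}
The coefficients of the different $\Xi_1|_{C_Y}$ are standard or equal to $1$. Hence, \emph{if $\delta<\frac16$, then it has exactly three points, all with coefficient less than $1$}. In that case $N\leq3$ and $(S,C+B)$ is plt. The triples in the statement of Step 1 are those with $\delta\leq\frac1{10}$, so we are done if $n\leq1$.

Let $n\geq2$. A $(K_Y+C_Y)$-MMP contracts only $(-1)$-curves disjoint from $C_Y$. It ends with a conic in $\bP^2$, or with a section $\sigma+a\ell$ in $\F_e$, where $a\geq e$ and $n=2a-e$.
\begin{itemize}
\item In the first case, the image of $\Xi$ has degree $3-2t>1$, so $N\geq4=n$.
\item In the second case, $\Xi\cdot\ell=2-t>1$, so $\rup\Xi\cdot\ell\geq2$. The curve $\sigma$ meets the section $a-e$ times, and any other horizontal curve $\Gamma$ meets it at least $a(\Gamma\cdot\ell)$ times. So $N\geq n$. If $a=1$, then $e=0$ and $n=2$, and using both rulings gives $N\geq4$.
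\end{itemize}
Except when $a=1$, some component $\Gamma$ of $\Xi$ has $\Gamma\cdot C_Y\geq2$.

As $N\geq n$, the inequalities \eqref{e:n} give $n\leq4$ and $\delta<\frac15$. If $\Gamma$ were exceptional, it would have coefficient $1$ in $\Xi_1$, forcing $\delta\geq\frac12$. So $\Gamma$ lies in $B_Y$, and \eqref{e:n} gives $\delta<\frac16$ in every case. Therefore $N\leq3$, which excludes $a=1$ and $n=4$. Now $\Gamma$ gives two points of the different with the same order, and this order is at least $3$ because $\delta>0$. By \eqref{e:n}, we get $30\delta<5-\frac43$. Only $(3,3,4)$ and $(2,5,5)$ remain.

\medskip
Let $P_i$ be the three points, let $m_i$ be their orders, and put $B_C=\Diff_C(B)$ and $e_i=\frac1{m_i}P_i$. Let $A$ be the quotient of $\Div(C,B_C)$ by the principal divisors and the restrictions of elements of $\Div(S,B)$. Write $a_i\in A$ for the class of $e_i$. The group $A$ is generated by the $a_i$. As $K_C+B_C$ is a restriction, we have
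\begin{equation}\label{e:rel}
m_1a_1=m_2a_2=m_3a_3=a_1+a_2+a_3 .
\end{equation}

For every Weil divisor $L$ on $S$, either $L-K_S$ or $-L$ is ample. So $H^1(S,\cO_S(L))=0$ by (S3)(c) and Serre duality. By (S1), we obtain the following lifting property.
\begin{itemize}
\item[(L)] If $G_0\in\Div(S,B)$ and $\gamma\sim G_0|_C$ is effective, then $\gamma=G|_C$ for an effective $G\sim G_0$ not containing $C$.
\end{itemize}

\noindent\textbf{Step 2.} \emph{We have $A=0$.}

The relations \eqref{e:rel} make $A$ finite. Let $o_i$ be the order of $a_i$. Suppose that $\gamma\geq0$ is trivial in $A$ and contains $e_i$ with multiplicity $g$, where $0<g<o_i$. We claim that
\begin{equation}\label{e:bezout}
C^2\leq\frac{o_i}g\deg\gamma .
\end{equation}
Lift $o_ie_i$ and $\gamma$ to $\Gamma$ and $G$ by (L). Every curve meets $C$, so the minimality of $o_i$ shows that $\Gamma$ is one of the generators of $\Div(S,B)$. As $g<o_i$, it is not contained in $G$.

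Since $m_i<p$, the index one cover at $P_i$, followed by a root of the boundary, is a smooth local cover of degree $m_i$. On it, $\Gamma$ and $G$ become Cartier divisors which cut the smooth preimage of $C$ with orders $o_i$ and $g$. Their intersection number there is at least $g$. As $S$ has Picard rank one,
\[
\frac g{m_i}\leq\Gamma\cdot G=\frac{(o_i/m_i)\deg\gamma}{C^2},
\]
which is \eqref{e:bezout}.

Suppose that $A\neq0$. For the orders $(2,3,m)$, the relations give $a_1=3a_3$, $a_2=2a_3$ and $(m-6)a_3=0$. So $o:=o_3>1$ divides $m-6$, and $\delta=\frac{m-6}{6m}$. If $o=2$, take $\gamma=e_1+e_3$ in \eqref{e:bezout} to get $\mu\leq\frac{6(m+2)}{m-6}\leq30$. If $o\geq3$, take $\gamma=e_2+(o-2)e_3$ to get
\[
\mu\leq\frac{2om}{(o-2)(m-6)}+\frac{6o}{m-6}\leq\frac{2(o+6)}{o-2}+6\leq24 .
\]

For the other four triples, $1/\delta$ is the least common multiple of the $m_i$. So $\frac1\delta(K_C+B_C)$ is the class of a point, and all the terms in \eqref{e:rel} vanish. Take $\gamma=\sum_{a_j\neq0}e_j$ and $g=1$. We find:
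\[
\begin{array}{c|cccc}
\text{orders}&(2,4,5)&(2,4,6)&(2,5,5)&(3,3,4)\\\hline
\text{class forced to vanish}&a_3&-&a_1&a_3\\
\text{order of a nonzero }a_i&2&2&5&3\\
\text{bound for }\deg\gamma&3/4&11/12&2/5&2/3\\
\text{bound for }\mu&30&22&20&24
\end{array}
\]
Each case contradicts $\mu>31$.

\medskip\noindent\textbf{Step 3.} \emph{Conclusion.}

Lift $e_i$ to a generator $\Gamma_i$ of $\Div(S,B)$. Applying (L) to $m_i\Gamma_i-m_j\Gamma_j$ and $\gamma=0$ shows that the Weil divisors $m_i\Gamma_i$ have the same class $L$. Let $s_i\in H^0(S,\cO_S(L))$ define them. Their restrictions are pairwise independent sections of $\cO_{\bP^1}(1)$. After rescaling, $s_1+s_2+s_3$ vanishes on $C$.

Suppose that $s_1+s_2+s_3=0$, and put $\varphi=s_1/s_2$. Then $d\varphi\neq0$, because $\varphi|_C$ has degree one. We have $\divi\varphi=m_1\Gamma_1-m_2\Gamma_2$ and $\divi(1+\varphi)=m_3\Gamma_3-m_2\Gamma_2$. Let $B'$ be the part of $B$ supported on the $\Gamma_i$, and put
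\[
G=(m_1-1)\Gamma_1+(m_3-1)\Gamma_3-(m_2+1)\Gamma_2 .
\]
Then $G$ is non-integral along $B'$, and it is ample as $G\cdot C=\delta$. From $d\varphi=\varphi\,d\log\varphi=(1+\varphi)\,d\log(1+\varphi)$, we see that $d\varphi$ is a section of $\Omega^1(\log\rup{B'})(-\rup G)$ in codimension one. This contradicts Proposition \ref{p:BS} for $(S,B')$.

So $L-C$ is linearly equivalent to an effective divisor, and $\mu\delta=C^2\leq1$. Thus $\delta<\frac1{31}$, the orders are $(2,3,7)$, and $C^2=\mu/42$. The effective divisor has degree $1-C^2<\frac{11}{42}$ on $C$, so it does not contain $C$. Its restriction to $C$ is then $0$ or $e_3$, which gives $\mu=42$ or $\mu=36$.
\end{proof}

We apply the theorem through the following inequality. If $B=\sum(1-\frac1{m_i})B_i$ and $q\geq1$ is an integer, then
\begin{equation}\label{e:round}
K+\rup B+\rdown{q(K+B)}\leq(q+1)(K+B)+\sum_{m_i\mid q}\frac1{m_i}B_i .
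\end{equation}
Indeed, $1+\rdown{q(1-\frac1m)}=q+1-\rup{q/m}$, and $\rup{q/m}\geq(q+1)/m$ unless $m\mid q$.

\begin{corollary}\label{c:top}
Let $(S,B)$ be a log del Pezzo pair of Picard rank one with standard coefficients over an algebraically closed field of characteristic $p\in\cP$. Then $K_S+\rup B+\rdown{q(K_S+B)}$ is anti-ample for every $q=p^j$ with $j\geq0$.
\end{corollary}

\begin{proof}
Otherwise the right hand side of \eqref{e:round} is nef. Let $B_1,\dots,B_r$ be the components with $m_i\mid q$. Then $r\geq1$, and $m_i\geq p$ for $i\leq r$.

We first check that $r\leq3$. Assume that $r\geq2$ and that $B_r$ has the least degree among these curves. Then $K_S+B_r+\frac23\sum_{i<r}B_i$ is anti-ample. By (S2), the pair $(S,\sum_{i\leq r}B_i)$ is lc, so the other $B_i$ meet $B_r$ at distinct points. Each contributes at least $\frac23$ to the different. Hence $\frac23(r-1)<2$.

Let $C$, of order $m$, be the curve among the $B_1,\dots,B_r$ for which $B_i/m_i$ has the largest degree. Then $K_S+B+\frac r{(q+1)m}C$ is nef. So the log canonical divisor becomes numerically trivial when the coefficient of $C$ is raised to some $1-\frac1\mu$ with
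\[
0<\frac1m\Big(1-\frac r{q+1}\Big)\leq\frac1\mu<\frac1m .
\]
The resulting pair is klt by (S2), and $\mu>m\geq31$, so Theorem \ref{t:gap} applies. It forces $r=1$, as a second $B_i$ would give a point of order at least $p$ on $C$. Thus $m<\mu\leq m+m/q\leq m+1$, and $m\in\{35,41\}$. But $m$ is a power of $p\neq41$, a contradiction.
\end{proof}

\subsection{Imperfect base fields}

\begin{theorem}\label{t:geom}
Let $k$ be separably closed, and let $(S,B)$ be a log del Pezzo pair of Picard rank one with standard coefficients and $H^0(S,\cO_S)=k$. Then $S_\kb$ is normal and $(S_\kb,B_\kb)$ is klt. In particular, the components of $B$ are geometrically reduced.
\end{theorem}

\begin{proof}
Call a closed point \emph{inseparable} if it is not $k$-rational. Its degree is then a positive power of $p$. Let $f\colon Y\to S$ be the minimal resolution; \emph{exceptional} will mean $f$-exceptional. Write $K_Y+\Delta=f^*(K_S+B)$, let $B_Y$ be the strict transform of $B$, and put $E=\Exc(f)+\rup{B_Y}$. It suffices to show that $(Y,\Delta)$ is geometrically normal and geometrically klt.

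An exceptional curve over an inseparable point has a field of constants larger than $k$. So it is not geometrically reduced, and its intersection numbers are divisible by $p$.

\medskip\noindent\textbf{Step 1.} \emph{The assertion holds over every rational point $x\in S$. The exceptional curves over $x$ are isomorphic to $\bP^1_k$, and they meet the rest of $E$ only at rational points.}

Take a log resolution at $x$ with as few curves as possible. Give these curves coefficient $1$, add the strict transform of $B$, and run the MMP of this dlt pair over $S$. It contracts the curves one at a time. When $V$ is contracted, it is a regular conic whose different has degree less than $2$ over $H^0(V,\cO_V)$. This field is the residue field of the image point, because $R^1\cO(-V)=0$ by \cite[Theorem 3.3]{Tan18}.

Suppose that the image point is rational. Then $V\cong\bP^1_k$. The nonzero coefficients of the different are at least $\frac12$, so its support consists of rational points. Away from that support the pair is snc along $V$, and by minimality the resolution is an isomorphism there. By descending induction along the MMP, all image points are rational. Hence the log resolution is log smooth over $k$ above $x$, with rational nodes, and Step 1 follows.

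\medskip\noindent\textbf{Step 2.} \emph{A smooth model.}

Let $\lambda=0.33$. The divisor $K_Y+\lambda E$ is not pseudo-effective, as its pushforward to $S$ is not. Its MMP gives $Y\to Z'$ with $Z'$ a Mori fibre space. There are two cases.

(a) $Z'$ is fibred over a curve. By (S4), we get a ruling $g\colon Y\to\bP^1_k$, and $E\cdot\ell\leq6$ for a fibre $\ell$ over a rational point. Let $Z$ be a relatively minimal regular model of $g$. Its closed fibres are integral conics over separably closed fields, so $Z\to\bP^1$ is smooth.

(b) $Z'$ has Picard rank one. Let $Z$ be its minimal resolution, which is dominated by $Y$. The curves contracted by $Z\to Z'$ have coefficient at most $\lambda<\frac13$ in the log pullback of $(Z',\lambda E_{Z'})$. Hence $Z'$ is canonical, and $-K_Z$ is nef and big. By (S4) and the argument in (a), the MMP of $Z$ ends with a smooth surface with $K^2\leq9$. As $K_Z^2>0$, all the centres of the blow-ups are rational. So $Z$ is smooth and $K_Z^2\leq9$. A curve $V$ contracted by $Z\to Z'$ is a smooth conic over a field of some degree $d$, with $V^2=-2d$. Over $\kb$ it is $d$ times a $(-2)$-curve, so $d=1$ and $V\cong\bP^1_k$.

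In both cases, factor $Y\to Y_1\to Z$ by blowing up the rational centres first. Then $Y_1$ is smooth, and $Y\to Y_1$ is an isomorphism over the rational points, where Step 1 applies. Let $E_1$ be the image of $E$ on $Y_1$. Call an inseparable point $Q\in Y_1$ \emph{simple} if at most one component of $E_1$ passes through $Q$, and this component is smooth over $k$ at $Q$.

\emph{In case (a), every inseparable point over a rational point of $\bP^1$ is simple.} Indeed, the horizontal components of $E_1$ avoid it as $E\cdot\ell<p$, and the fibre of $Y_1$ consists of copies of $\bP^1_k$ with rational nodes.

\emph{In case (b), every inseparable point is simple.} To see this, write $E_{Z'}\equiv-cK_{Z'}$, where $c<1/\lambda$. Let $\Gamma\neq\Gamma'$ be the strict transforms on $Z$ of components of $E_{Z'}$. Then $0<-K_Z\cdot\Gamma\leq9c<p$, so $\Gamma$ is geometrically reduced. Moreover,
\[
\Gamma\cdot\Gamma'\leq\tfrac94c^2<21,\qquad p_a(\Gamma)\leq1+\tfrac92c(c-1)<29 .
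\]
A curve $V$ contracted by $Z\to Z'$ has multiplicity at most $1$ in the pullback of $E_{Z'}$, so $\Gamma\cdot V\leq2$. The bound on $p_a$ shows that $\Gamma$ has multiplicity at most $8$ everywhere, and that it is regular at inseparable points. Thus any two components of $E_1$ have intersection number less than $p$, and they cannot meet at an inseparable point.

It remains to see that the normalisation of $\Gamma$ is smooth. If $\Gamma$ comes from an exceptional curve, this is Step 1. If it comes from $B$, its coefficient is at least $\frac12$, so its image on $Z'$ is numerically at most $-2K_{Z'}$ and $p_a(\Gamma)\leq10$. A regular geometrically integral curve which is not smooth has genus at least $\frac{p-1}2$ \cite{Tat52}, so we are done.

\medskip
We use the Picard rank through the following observation. Let $T\subseteq Y$ be a negative semi-definite configuration of curves without rational points. Suppose that every exceptional curve which meets $T$ and is not contained in it lies over a rational point. Then
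\begin{itemize}
\item[($\dagger$)] every non-exceptional curve $\Gamma\subseteq T$ meets an exceptional curve not contained in $T$.
\end{itemize}
Indeed, $f^*f(\Gamma)$ has positive square, so $\Gamma$ meets a connected component of $\Exc(f)$ which is not contained in $T$. This component lies over a rational point, and so by Step 1 none of its curves is in $T$.

\medskip\noindent\textbf{Step 3.} \emph{The assertion holds over every simple point $Q$.}

This is clear if $Y\to Y_1$ is an isomorphism over $Q$. Otherwise ($\dagger$) applies to the fibre $T$ over $Q$. All $(-1)$-curves are non-exceptional. So the unique component of $E_1$ through $Q$ comes from an exceptional curve $V$, and $V$ meets every non-exceptional curve in $T$. As its image is regular at $Q$, the curve $V$ meets only one curve $\Gamma$ in $T$. Hence $\Gamma$ is the only $(-1)$-curve in $T$, and every blow-up over $Q$ is centred on the strict transform of $V$.

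Thus $T$ is a chain of exceptional $(-2)$-curves followed by $\Gamma$. By Step 1, the curve $\Gamma$ is not in $B_Y$. It follows that near $T$ the divisor $\Delta$ is supported on $V$.

Choose \'etale coordinates $(u,y)$ at $Q$ with $V=\{y=0\}$. Then $Q=\{y=h=0\}$, where $h=u^d-\tau$ with $\tau\in k$ and $d=\deg Q$. Over $\kb$ we have $h=w^d$ for $w=u-\tau^{1/d}$. In the charts of the blow-ups, $Y$ is smooth along $V$, and it is either smooth or of the form $\{y'z'=h\}$ elsewhere. So $Y_\kb$ has only $A_{d-1}$-singularities near $T$, and they lie off $\Delta$.

\medskip\noindent\textbf{Step 4.} \emph{In case (a), the assertion holds along the fibre $Y_P$ over every inseparable point $P\in\bP^1$.}

Let $\kappa$ be the residue field of $P$ and $d\geq31$ its degree. Then $P$ is defined by some $h=u^d-\tau$, and again $h=w^d$ over $\kb$.

A horizontal exceptional curve has degree at most $6$ over $\bP^1$. So it lies over a rational point of $S$ and is isomorphic to $\bP^1_k$. Its ramification divisor has degree at most $10$, so it is \'etale over $P$. By ($\dagger$), every $(-1)$-curve in $Y_P$ has multiplicity one and field of constants $\kappa$. Therefore each blow-up of $Y\to Z$ over $P$ is centred at a smooth $\kappa$-point of the fibre. Hence $Y_P$ is a reduced nodal curve with $\kappa$-rational nodes. Near this fibre, $Y_\kb$ is smooth except at the nodes, where it has the form $yz=w^d$.

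\emph{We claim that every divisor $v$ over $Y_\kb$ with $v(w)=1$ has coefficient $c\leq2$ in the log pullback of $\Delta$.} The log pullback to the minimal resolution of the normalisation of $Y_\kb$ is effective. Its horizontal coefficients are less than $1$, since $E\cdot\ell<p$. Extract $v$, and then contract to some $\F_e$ without contracting $v$; this is possible as $v$ has multiplicity one in its fibre. The pushforward of the log canonical divisor is anti-nef. If $c\geq0$, its intersection with $\sigma$ is at least $(e-2)-e+c$, which proves the claim.

In particular, the components of $Y_P$ have coefficient at most $2/d<\frac14$ in $\Delta$. So none of them lies in $B_Y$, and the exceptional ones are $(-2)$-curves disjoint from $B_Y$. These form entire connected components of $\Exc(f)$, and thus their coefficients vanish. The horizontal exceptional curves are transverse to $Y_P$, and by Step 1 they meet no other component of $\Delta$ there. It remains to consider a point $Q\in B_Y\cap Y_P$. It is $\kappa$-rational, as $\rup{B_Y}\cdot\ell\leq3$.

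Suppose that $Q$ is a node of $Y_P$. Take the monomial valuation with $v(w)=1$, $v(y)=\rdown{d/2}$ and $v(z)=\rup{d/2}$. Its coefficient is at least $\frac12\rdown{d/2}>2$, contradicting the claim.

So $(w,y)$ are coordinates on $Y_\kb$ at $Q$, for some function $y$ on $Y$. Let $\beta$ and $j\leq3$ be the local intersection numbers over $\kappa$ of $Y_P$ with $B_Y$ and with $\rup{B_Y}$. Suppose that $\beta>1$. Then either $j=2$ and $\beta\geq\frac76$, or $j=3$ and $\beta\geq\frac32$. Take the monomial valuation with $v(w)=1$ and $v(y)=\rdown{d/j}$. A component of $B_Y$ with local intersection number $i$ has its equation in the ideal $(y^i,w^d)$. So the coefficient of $v$ is at least $(\beta-1)\rdown{d/j}\geq\frac{15}6>2$, a contradiction.

Hence $\beta\leq1$. By inversion of adjunction, $(Y_\kb,B_Y+\{w=0\})$ is lc at $Q$, and so $(Y_\kb,B_Y)$ is klt there.
\end{proof}

\section{The Cartier operator and the main theorems}\label{s:cartier}

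\subsection{Surfaces of Fano type}

\begin{proposition}\label{p:van}
Let $(S,B)$ be a log del Pezzo pair with standard coefficients over an $F$-finite field $k$ of characteristic $p\in\cP$. Let $U\subseteq S$ be the complement of a finite set, such that $U$ and $\rup B|_U$ are regular. Then, for all $i,j\geq0$ and $q=p^j$,
\[
H^0\big(U,\Omega^i_U(\log\rup B)(\rdown{q(K_S+B)})\big)=0 .
\]
\end{proposition}

\begin{proof}
We may assume that $k=H^0(S,\cO_S)$. Differentials commute with separable algebraic base change, so we may also assume that $k$ is separably closed. Sections inject under birational contractions. After running a $(K_S+B)$-MMP, we may therefore assume that $S$ is a Mori fibre space.

Suppose that the base is a curve. The generic fibre $\ell$ is a smooth conic, and $\rup B|_\ell$ is \'etale of degree at most three. The restriction of $\Omega^i(\log\rup B)$ to $\ell$ is filtered by sums of copies of $\cO_\ell$ and $\omega_\ell(\rup B)$. The divisor $\rdown{q(K_\ell+B|_\ell)}$ has negative degree. Raising the coefficients of the points of order at least $p$ to $1$ keeps the degree of $B|_\ell$ at most $2$: if there are three points and one has order at least $p$, the other two have order $2$. So the right hand side of \eqref{e:round} has negative degree on $\ell$ as well, and there are no sections.

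Suppose that $S$ has Picard rank one. By Theorem \ref{t:geom}, the pair $(S_\kb,B_\kb)$ is log del Pezzo of Picard rank one with standard coefficients. Removing finitely many points, we may assume that $U$ and $\rup B|_U$ are smooth over $k$. The sequence
\[
0\to\Omega^1_k\otimes_k\cO_U\to\Omega^1_U(\log\rup B)\to\Omega^1_{U/k}(\log\rup B)\to0
\]
filters $\Omega^i_U(\log\rup B)$ by sums of copies of $\Omega^a_{U/k}(\log\rup B)$ with $0\leq a\leq2$. For these sheaves we may pass to $\kb$. The case $a=0$ is clear, the case $a=1$ is Proposition \ref{p:BS} with $G=-q(K_S+B)$, and the case $a=2$ is Corollary \ref{c:top}.
\end{proof}

\begin{theorem}\label{t:surface}
Let $(S,B)$ be a surface pair of Fano type with standard coefficients over an $F$-finite field $k$ of characteristic $p\in\cP$. Then $(S,B)$ is uniformly quasi-$F^\infty$-split.
\end{theorem}

\begin{proof}
We use the method of \cite[Theorem 5.13]{KTT1}. Let $\phi\colon S\to S'$ be the ample model of $-(K_S+B)$, and put $B'=\phi_*B$. Then $(S',B')$ is log del Pezzo with standard coefficients, and $K_S+B\leq\phi^*(K_{S'}+B')$.

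Take a log resolution $Y\to S'$ of $(S',B')$ which factors through a morphism $f\colon Y\to S$. Let $E$ be the reduced sum of its exceptional curves and the strict transform of $B'$. Add a small effective exceptional divisor to the pullback of $K_{S'}+B'$, to obtain an anti-ample $\Q$-divisor $D$ with
\[
D\geq f^*(K_S+B),\qquad\rdown D\leq K_Y,\qquad\operatorname{Supp}\{D\}\subseteq E .
\]
For $D'=p^jD$, write $\Omega^i(D'):=\Omega^i_Y(\log E)(\rdown{D'})$. By Proposition \ref{p:van} for $(S',B')$, these sheaves have no nonzero global sections.

The higher Cartier operator gives coherent sheaves $\mathcal B_n(D')$ and $\mathcal Z_n(D')$, with $\mathcal Z_0(D')=\Omega^1(D')$, and exact sequences
\begin{gather*}
0\to W_n\cO_Y(D')\xrightarrow{F}F_*W_n\cO_Y(pD')\to\mathcal B_n(D')\to0,\\
0\to\mathcal B_n(D')\to\mathcal Z_n(D')\to\Omega^1(D')\to0,\\
0\to\mathcal Z_n(D')\to F_*\mathcal Z_{n-1}(pD')\to F_*\Omega^2(pD').
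\end{gather*}
They are constructed in \cite[Subsection 5.2, Lemmas 5.8 and 5.9]{KTT1} for snc pairs essentially of finite type over a perfect field. They hold here too. Indeed, $(Y,E,D)$ descends to snc data over all large finitely generated subfields of $k$, and the sheaves and maps above commute with the filtered colimit over these subfields.

The last two sequences give injections
\[
H^1(Y,\mathcal B_n(p^jD))\hookrightarrow H^1(Y,\mathcal Z_n(p^jD))\hookrightarrow H^1(Y,\Omega^1(p^{n+j}D)).
\]
By Serre duality and Serre vanishing, there is an $n$ for which the last group is zero for all $j\geq0$. The first sequence then shows that $N_n(D)=0$.

Finally, pullback maps $N_n(K_S+B)$ to $N_n(D)$. It is injective on $M_1$, because its composition with $M_1(D)\to H^2(Y,\omega_Y)$ is the isomorphism $H^2(S,\omega_S)\cong H^2(Y,\omega_Y)$. Hence $\rho(N_n(K_S+B))=0$.
\end{proof}

\subsection{Proof of Theorem \ref{A}}\label{ss:proofA}
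Theorems \ref{t:IOA} and \ref{t:surface} show that (1) implies (2). Quasi-$F$-regular rings are quasi-$F$-split, so (2) implies (3). Proposition \ref{p:ex} below shows that (3) implies (1). \qed

\begin{corollary}\label{c:codim3}
Let $X$ be a normal integral $F$-finite scheme of characteristic $p\in\cP$. Let $\Delta$ have standard coefficients, and suppose that $(X,\Delta)$ is locally of klt type. Then $(X,\Delta)$ is locally quasi-$F$-split outside a closed subset of codimension at least four. If $X$ is affine and $\dim X\leq3$, then $(X,\Delta)$ is quasi-$F$-split in the sense of \cite{KTT1}.
\end{corollary}

\begin{proof}
At points of codimension at most two the pair is klt, hence $+$-regular \cite[Theorem 7.14]{BMP23} and so quasi-$F$-split. At points of codimension three, apply Theorem \ref{A}. On an affine scheme, being $n$-quasi-$F$-split is the surjectivity of a map of coherent sheaves \cite[Lemma 3.10]{KTT1}. The loci where these maps are surjective are open and increase with $n$. They stabilise as $X$ is Noetherian, and both assertions follow.
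\end{proof}

\noindent By \cite{TY26}, the codimension cannot be improved for any $p$.

\section{Appendix: the remaining primes}

The examples below follow the pattern of those in \cite{CTW18} and \cite{TY26}. The failure for $p=41$ is due to \cite[Theorem B]{KTT2}.

We use the Fedder-type criterion of \cite[Theorem A and Corollary 4.19]{KTY22}. Let $f$ be a polynomial over a perfect field, and let $\m$ be the ideal of the origin. The criterion shows that $\{f=0\}$ is not quasi-$F$-split at the origin in each of the following cases:
\begin{enumerate}
\item[(i)] $f^{p-2}\in\m^{[p]}$;
\item[(ii)] $p=2$, $f\in\m^{[2]}$, and the sum of the products of pairs of distinct terms of $f$ lies in $\m^{[4]}$.
\end{enumerate}

\begin{proposition}\label{p:ex}
For a prime $p\notin\cP$, let $g\in\overline\F_p[x,y,z]$ be given by the table
\[
\begin{array}{c|l||c|l}
p&g&p&g\\\hline
2&x^5+y^5+z^5&17&x^2+y^3+z^9\\
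3&x^4+y^4+z^4&19&x^2+y^4+z^5\\
5&x^2+y^6+z^6&23&x^2+y^3+z^8\\
7&x^2+y^4+z^8&29&x^2+y^3+yz^5\\
11&x^3+y^3+z^4&41&x^2+y^3+z^7\\
13&x^2+y^3z+yz^5&&
\end{array}
\]
Then $X=\{w^p+g=0\}\subseteq\mathbb A^4$ is $\Q$-factorial, and the origin is an isolated canonical singularity of $X$ which is not quasi-$F$-split.
\end{proposition}

\begin{proof}
In each case the partial derivatives of $g$ vanish simultaneously only at the origin. So $X\setminus\{0\}$ is smooth and $X$ is normal. As $X$ is finite and purely inseparable over $\mathbb A^3$, it is $\Q$-factorial.

Assign weights to the variables so that $w^p+g$ has weight one. The weights of $x,y,z$ add up to $\frac35$ if $p=2$, and to $\frac p{p+1}$ otherwise. As $w$ has weight $\frac1p$, the sum of all four weights exceeds one. So the exceptional divisor $E$ of the weighted blow-up $Y=((X\setminus\{0\})\times\mathbb A^1)/\mathbb G_m$ has positive log discrepancy. The pair $(Y,E)$ is \'etale locally a quotient of a smooth pair by a finite diagonalisable group, hence toric and plt. Therefore $X$ is klt. Being Gorenstein, it is canonical.

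For $p=2$, condition (ii) holds, as each product is divisible by a fifth power of a variable. For $p\geq3$, condition (i) is equivalent to $g^{p-2}\in(x^p,y^p,z^p)$. Consider a product of the three terms of $g$, with exponents $a,b,c$, which is not in this ideal. It is enough to show that $a+b+c\leq p-3$.
\begin{itemize}
\item If $g=x^{m_1}+y^{m_2}+z^{m_3}$, then $a+b+c\leq\sum\rdown{(p-1)/m_i}$, which equals $p-3$ in every such row of the table.
\item If $p=13$, then $a\leq6$, $3b+c\leq12$ and $b+5c\leq12$. Hence $b+c\leq4$.
\item If $p=29$, then $a\leq14$, $c\leq5$ and $3b+c\leq28$. Hence $b+c\leq12$.\qedhere
\end{itemize}
\end{proof}

\end{document}
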